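\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title[Bisecting convex bodies]{Bisecting convex bodies by free-boundary disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that among all convex bodies in $\R^3$ of given volume, the ball, and only the ball, maximizes the least area needed to cut the body into two parts of equal volume. This settles the three-dimensional version of P\'olya's fence problem. More strongly, we show that the ball maximizes the min-max width, with a stability estimate. The proof uses the optimal foliations of Haslhofer-Ketover and a sharp estimate for minimal disks of index one to show that under mean curvature flow the width decreases at rate at most $4\pi$.
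\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Our starting point is the following theorem, which answers a question raised by P\'olya \cite{Polya} in 1958 (see also \cite{CFG}):

\begin{theorem}[{shortest fences \cite{EFKNT}}]\label{thm_fence}
Among all convex sets of given area in the plane, the disk, and only the disk, maximizes the length of the shortest area-bisecting curve.
\end{theorem}

This was proved in 2012 by Esposito-Ferone-Kawohl-Nitsch-Trombetti. They also showed that one cannot get by with straight fences: for bisecting chords the maximizer is not the disk but the Auerbach triangle.\\

To state the corresponding problem in space, let $M\subset\R^3$ be a convex body, i.e. a compact convex set with nonempty interior. Denote by $P(E;M)$ the perimeter of a set $E$ in the interior of $M$, and consider the isoperimetric profile
\begin{equation}
I_M(v):=\inf\{P(E;M)\,:\,E\subset M,\ |E|=v\}.
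\end{equation}
Define the volume radius $R=R(M)$ by $|M|=\frac{4\pi}{3}R^3$. If $M$ is a ball, then an equatorial disk is the best bisecting surface, so $I_M(|M|/2)=\pi R^2$, see \cite{BM,BS}.

\begin{conj}[{bisecting surfaces}]\label{conj_main}
Every convex body $M\subset\R^3$ satisfies $I_M(|M|/2)\leq \pi R(M)^2$.
\end{conj}

This is the three-dimensional, half-volume case of the convex body isoperimetric conjecture \cite{Morgan,Berry}, which predicts that the ball has the largest isoperimetric profile among convex bodies of the same volume. For centrally symmetric bodies, Conjecture \ref{conj_main} (bisecting surfaces) follows by averaging over the planes through the center. Bogosel-Oudet \cite{BO} found numerical evidence for the general case. At the other end of the profile, the asymptotics for small volumes were determined by Fall \cite{Fall}, and partial results for arbitrary areas in the plane were obtained by Wang-Wang \cite{WW}. The width-volume inequality of Guth \cite{Guth} gives the conjectured estimate up to a constant factor. As far as we know, the sharp estimate for general convex bodies has not been established in any dimension above two.\\

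Our main result confirms the conjecture and identifies the equality case:

\begin{theorem}[bisecting surfaces]\label{thm_main}
Every convex body $M\subset\R^3$ satisfies
\begin{equation}
I_M(|M|/2)\leq \pi R(M)^2,
\end{equation}
with equality if and only if $M$ is a ball.
\end{theorem}

As in the plane \cite{EFKNT}, this determines which convex body has the best relative isoperimetric inequality. For $a\geq 2/3$, set
\begin{equation}
\gamma_a(M):=\inf_{0<v\leq |M|/2}\frac{I_M(v)}{v^a}.
\end{equation}
For example, $\gamma_1$ is the Neumann Cheeger constant, and $\gamma_{2/3}$ is the scale-invariant relative isoperimetric constant.

\begin{corollary}[isoperimetric constants]\label{cor_const}
For every $a\geq 2/3$, the ball is the unique maximizer of $\gamma_a$ among convex bodies in $\R^3$ of given volume.
\end{corollary}

We in fact control a whole family of surfaces that sweeps out $M$. Define the \emph{width} by
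\begin{equation}\label{def_W}
W(M):=\inf_{\{\Omega_s\}}\ \sup_{s\in[-1,1]}P(\Omega_s;M),
\end{equation}
where the infimum is over all increasing families of measurable sets $\Omega_s\subset M$ whose volume varies continuously from $0$ to $|M|$. Clearly, $I_M(v)\leq W(M)$ for all $v$. We measure the distance of $M$ from a ball by the Fraenkel asymmetry
\begin{equation}
\alpha(M):=\min_{x\in\R^3}\frac{|M\triangle B_{R(M)}(x)|}{|M|}.
\end{equation}
Call $M$ a \emph{smooth body} if $\partial M$ is smooth with positive definite second fundamental form. By Gr\"uter-Jost \cite{GruterJost}, every smooth body contains an embedded free-boundary minimal disk (for more solutions, see \cite{HK,SSWZ}). Denote by $\omega(M)$ the least area of such a disk.

\begin{theorem}[width and volume]\label{thm_width}
There is a universal constant $c>0$, such that every convex body $M\subset\R^3$ satisfies
\begin{equation}\label{eq_width}
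W(M)\leq \big(1-c\,\alpha(M)^3\big)\,\pi R(M)^2.
\end{equation}
If $M$ is a smooth body, then the same bound holds for $\omega(M)$, and $M$ is foliated by disks of area at most $\omega(M)$.
\end{theorem}

In contrast to Theorem \ref{thm_main} (bisecting surfaces), this has no counterpart in the plane. There the role of $\omega$ is played by the length of the shortest double normal, and by a theorem of P\'al \cite{Pal} this length is largest for the equilateral triangle.\\

The link between width and volume is the mean curvature flow. By Huisken \cite{Huisken}, every smooth body $M$ evolves through smooth bodies $M_t$ and shrinks to a point at some finite time $T(M)$. We prove:

\begin{theorem}[monotonicity]\label{thm_mon}
Along the mean curvature flow of a smooth body, $\omega(M_t)+4\pi t$ is nondecreasing. In particular,
\begin{equation}\label{eq_ext}
\omega(M)\leq 4\pi\, T(M).
\end{equation}
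\end{theorem}

For a shrinking ball the monotone quantity is constant. The theorem also yields an extrinsic analogue of the min-max rigidity theorem of Marques-Neves \cite{MN}. Here and below, $H$ denotes the sum of the principal curvatures of $\partial M$.

\begin{corollary}[mean curvature]\label{cor_H}
Every smooth body with $H\geq 2$ satisfies $\omega(M)\leq\pi$, with equality if and only if it is a unit ball.
\end{corollary}

The constant $4\pi$ in Theorem \ref{thm_mon} (monotonicity) comes from the following estimate, which does not require any convexity:

\begin{theorem}[boundary estimate]\label{thm_bdry}
Let $M\subset\R^3$ be a smooth domain, and let $\Sigma\subset M$ be an embedded free-boundary minimal disk of Morse index at most one. Then
\begin{equation}
\int_{\partial\Sigma}H\leq 4\pi.
\end{equation}
\end{theorem}

Let us outline the argument. The key idea is taken from Haslhofer-Ketover \cite{HK}. Using the free-boundary flow with surgery \cite{Haslhofer}, they showed that the least-area free-boundary minimal disk $\Sigma_0$ is the strictly largest leaf of a foliation of $M$ by disks. They used this optimal foliation to construct a second minimal disk. We use it instead as a competitor for nearby bodies. If $\partial M$ moves by mean curvature, then to first order only the largest leaf matters, and its area changes at rate $-\int_{\partial\Sigma_0}H$. Since $\Sigma_0$ has index one, this rate is at least $-4\pi$. On the other hand, by the Minkowski and isoperimetric inequalities $\pi R(M_t)^2$ decreases at rate at least $4\pi$. Both quantities vanish at the extinction time, so initially $\omega(M)\leq \pi R(M)^2$. Finally, some leaf of the foliation bisects the volume.\\

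Differentiating a width along a flow, with the help of an optimal sweepout and an index one estimate, is the strategy that Marques-Neves \cite{MN} developed for the Ricci flow. For convex hypersurfaces moving by mean curvature, Colding-Minicozzi \cite{CM} proved an inequality in the opposite direction for the width of sweepouts by curves. For isoperimetric properties of the flow itself, see also the recent work of Choi-Du-Park-Youn \cite{CDPY}.

Regarding Theorem \ref{thm_bdry} (boundary estimate), along $\partial\Sigma$ the function $H$ is the sum of the geodesic curvature of $\partial\Sigma$ and the curvature of $\partial M$ in the direction normal to $\Sigma$. Conformal balancing, as in Chen-Fraser-Pang \cite{CFP} and Mendes \cite{Mendes}, bounds the integral of the second term by $2\pi$ in the convex case. However, by Gauss-Bonnet the integral of the first term exceeds $2\pi$ unless $\Sigma$ is flat. To treat both terms at once, we use coordinates of harmonic vector fields as test functions, an idea of Ros \cite{Ros} that was brought to the free-boundary setting by Ambrozio-Carlotto-Sharp \cite{ACS}. We impose no boundary condition on these fields, and choose them according to $H$ by a gauge transformation on the boundary circle. The operator that appears in this step is the Lax operator of the Benjamin-Ono equation, and the eigenvalue bound we need is familiar in that context, cf. \cite{GK}. We include the short proof.\\

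Finally, let us point out what remains open. We do not prove the convex body isoperimetric conjecture for general volume fractions. Also, our argument is specific to $\R^3$, where the integral in Theorem \ref{thm_bdry} (boundary estimate) is scale-invariant.

\section{The monotonicity argument}

In this section we prove all results stated above, assuming Theorem \ref{thm_bdry} (boundary estimate). The latter is established independently in Section \ref{sec_bdry}.

Unless stated otherwise, $M$ is a smooth body with outward unit normal $N$ and second fundamental form $h>0$, and $H=\operatorname{tr}h$. A free-boundary minimal disk is a smooth properly embedded minimal disk $\Sigma\subset M$ that meets $\partial M$ orthogonally. Its outward conormal is $N$, so for every vector field $Z$ on $\R^3$ the first variation of area is
\begin{equation}\label{first_var}
\int_\Sigma\operatorname{div}_\Sigma Z=\int_{\partial\Sigma}\langle Z,N\rangle .
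\end{equation}
Let $\nu$ be a unit normal of $\Sigma$ and $A$ its second fundamental form. For variations that keep the boundary on $\partial M$ and have normal velocity $\phi$, the second variation of area is
\begin{equation}\label{second_var}
Q[\phi]=\int_\Sigma\left(|\nabla\phi|^2-|A|^2\phi^2\right)-\int_{\partial\Sigma}h(\nu,\nu)\phi^2 .
\end{equation}
The Morse index of $\Sigma$ is the largest dimension of a subspace of $C^\infty(\Sigma)$ on which $Q$ is negative definite.

\subsection{Foliations by disks}
We work with the following class of sweepouts.

\begin{definition}[disk foliation]
A \emph{disk foliation} of $M$ is a family $\{\Sigma_s\}_{s\in[-1,1]}$ of pairwise disjoint sets with union $M$, such that:
\begin{enumerate}
\item $\{\Sigma_s\}_{s\in(-1,1)}$ is a smooth family of properly embedded disks that meet $\partial M$ transversally.
\item $\Sigma_{-1}$ and $\Sigma_1$ are points of $\partial M$, and for $s\to\pm1$ we have $|\Sigma_s|\to0$ and $\Sigma_s\to\Sigma_{\pm1}$ in the Hausdorff sense.
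\end{enumerate}
\end{definition}

For example, the sections of $M$ by parallel planes form a disk foliation. Note also that diffeomorphisms map disk foliations to disk foliations.

\begin{lemma}[enclosed regions]\label{lem_regions}
Let $\{\Sigma_s\}$ be a disk foliation of $M$, and set $\Omega_s:=\bigcup_{r\leq s}\Sigma_r$. Then $P(\Omega_s;M)\leq|\Sigma_s|$. Moreover, for every measurable set $E\subset M$ the function $s\mapsto|\Omega_s\cap E|$ increases continuously from $0$ to $|E|$.
\end{lemma}

\begin{proof}
The leaves depend continuously on $s$ in the Hausdorff sense, so $\Omega_s$ and $\bigcup_{r\geq s}\Sigma_r$ are compact. These two sets cover $M$ and intersect in $\Sigma_s$. Hence the relative boundary of $\Omega_s$ is contained in $\Sigma_s$, which gives the first assertion. The second one follows from $\bigcap_{r>s}\Omega_r=\Omega_s$ and $\bigcup_{r<s}\Omega_r=\Omega_s\setminus\Sigma_s$, since every leaf has volume zero.
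\end{proof}

Given a disk foliation, let $\Pi$ be the set of all families $\{\psi_s(\Sigma_s)\}$, where $\psi_s$ is a smooth family of diffeomorphisms of $M$ with $\psi_{\pm1}=\mathrm{id}$. Set
\begin{equation}
\omega_\Pi:=\inf_{\{\Gamma_s\}\in\Pi}\ \sup_{s\in[-1,1]}|\Gamma_s|.
\end{equation}
We need the following special case of the min-max theorem, as stated in \cite[Theorem 2.2]{HK}:

\begin{theorem}[{min-max theorem \cite{GruterJost,Jost,Franz}}]\label{thm_minmax}
If $\omega_\Pi>0$, then there are a free-boundary minimal disk $\Sigma\subset M$ and a positive integer $k$ with $\omega_\Pi=k|\Sigma|$.
\end{theorem}

\begin{corollary}[largest leaf]\label{cor_leaf}
Every disk foliation of $M$ satisfies
\begin{equation}
\sup_{s\in[-1,1]}|\Sigma_s|\geq\omega(M).
\end{equation}
\end{corollary}

\begin{proof}
For every family in $\Pi$, the volume of $\psi_s(\Omega_s)$ varies continuously from $0$ to $|M|$, so one of the slices bisects $M$. By the relative isoperimetric inequality, $\omega_\Pi\geq I_M(|M|/2)>0$. Theorem \ref{thm_minmax} (min-max theorem) now gives $\sup_s|\Sigma_s|\geq\omega_\Pi\geq\omega(M)$.
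\end{proof}

\subsection{Optimal foliations}
The main input from \cite{HK} is that this bound is attained, with a nondegenerate maximum:

\begin{theorem}[{optimal foliation \cite[Proposition 2.4 and Theorem 2.8]{HK}}]\label{thm_opt}
Every smooth body $M$ has a disk foliation $\{\Sigma_s\}$, such that $\Sigma_0$ is a free-boundary minimal disk with $|\Sigma_0|=\omega(M)$, and such that for some $\mu=\mu(M)>0$ we have
\begin{equation}\label{eq_opt}
|\Sigma_s|\leq\omega(M)-\mu s^2\qquad\textrm{for all } s\in[-1,1].
\end{equation}
\end{theorem}

The next fact is also part of \cite[Theorem 2.8]{HK}. For the reader's convenience we give the argument, which goes back to \cite{MN}.

\begin{lemma}[index]\label{lem_index}
The middle leaf $\Sigma_0$ has Morse index one.
\end{lemma}

\begin{proof}
Let $\phi$ be the normal velocity of the foliation at $s=0$. By \eqref{eq_opt} we have $Q[\phi]\leq-2\mu<0$, so the index is at least one.

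Suppose that $Q$ is negative definite on a two-dimensional space. This space contains a function $\chi\neq0$ that is $Q$-orthogonal to $\phi$. Extend $\chi\nu$ to a vector field on $M$ that is tangent to $\partial M$, denote its flow by $\Psi_\tau$, and set $f(s,\tau):=|\Psi_\tau(\Sigma_s)|$. The origin is a critical point of $f$, and the Hessian there is the negative definite form $(x,y)\mapsto Q[x\phi+y\chi]$. Hence, there are $\delta,\mu'>0$ with
\begin{equation}
f(s,\tau)\leq\omega(M)-\mu'\tau^2\qquad\textrm{for } |s|,|\tau|\leq\delta.
\end{equation}
For $|s|\geq\delta$ and $|\tau|\leq\delta$, the bound \eqref{eq_opt} gives
\begin{equation}
f(s,\tau)\leq(1+C|\tau|)(\omega(M)-\mu\delta^2).
\end{equation}
Thus $\sup_sf(s,\tau)<\omega(M)$ for small $\tau\neq0$. Since $\{\Psi_\tau(\Sigma_s)\}$ is a disk foliation, this contradicts Corollary \ref{cor_leaf} (largest leaf).
\end{proof}

\subsection{Evolution of the width}
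Let $\{M_t\}_{t\in[0,T)}$ be the mean curvature flow starting at $M$, so that $\partial M_t$ moves with velocity $-HN$. By \cite{Huisken}, each $M_t$ is a smooth body, $T=T(M)$ is finite, and $M_t$ shrinks to a point for $t\to T$. We abbreviate $\omega(t):=\omega(M_t)$.

Fix $t_1\in(0,T)$. Choose a smooth family of vector fields $\{Z_t\}_{t\in[0,t_1]}$ on $\R^3$, supported in a fixed compact set, with $Z_t=-HN$ on $\partial M_t$. Denote by $\Phi_{t,t'}$ its flow from time $t'$ to time $t$. Then $\Phi_{t,t'}(M_{t'})=M_t$, and there is a constant $C<\infty$, such that every surface $S$ satisfies
\begin{equation}\label{eq_lip}
|\Phi_{t,t'}(S)|\leq e^{C|t-t'|}|S|\qquad\textrm{for all } t,t'\in[0,t_1].
\end{equation}

\begin{proposition}[one-sided derivative]\label{prop_der}
The function $\omega$ is continuous on $[0,t_1]$. Moreover, given $t_\ast\in(0,t_1]$ and $\eps>0$, for all $t<t_\ast$ sufficiently close to $t_\ast$ we have
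\begin{equation}\label{eq_der}
\omega(t)\leq\omega(t_\ast)+(4\pi+\eps)(t_\ast-t).
\end{equation}
\end{proposition}

\begin{proof}
The image of an optimal foliation of $M_{t'}$ under $\Phi_{t,t'}$ is a disk foliation of $M_t$. By Corollary \ref{cor_leaf} (largest leaf) and \eqref{eq_lip}, we thus get $\omega(t)\leq e^{C|t-t'|}\omega(t')$ for all $t,t'\in[0,t_1]$. This shows continuity.

Now, let $\{\Sigma_s\}$ be an optimal foliation of $M_{t_\ast}$, and set
\begin{equation}
a(s,t):=|\Phi_{t,t_\ast}(\Sigma_s)|.
\end{equation}
This function is smooth for $|s|<1$. By Lemma \ref{lem_index} (index), we can apply Theorem \ref{thm_bdry} (boundary estimate) to $\Sigma_0$. Together with \eqref{first_var} this yields
\begin{equation}
\partial_ta(0,t_\ast)=\int_{\partial\Sigma_0}\langle Z_{t_\ast},N\rangle=-\int_{\partial\Sigma_0}H\geq-4\pi.
\end{equation}
Choose $\delta>0$ such that $\partial_ta\geq-4\pi-\eps$ on $[-\delta,\delta]\times[t_\ast-\delta,t_\ast]$. On this rectangle we obtain
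\begin{equation}
a(s,t)\leq|\Sigma_s|+(4\pi+\eps)(t_\ast-t)\leq\omega(t_\ast)+(4\pi+\eps)(t_\ast-t).
\end{equation}
For $|s|\geq\delta$, combining \eqref{eq_opt} and \eqref{eq_lip} gives
\begin{equation}
a(s,t)\leq e^{C(t_\ast-t)}\left(\omega(t_\ast)-\mu\delta^2\right),
\end{equation}
which is less than $\omega(t_\ast)$ if $t$ is close enough to $t_\ast$. Since $\omega(t)\leq\sup_sa(s,t)$ by Corollary \ref{cor_leaf} (largest leaf), this proves \eqref{eq_der}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_mon} (monotonicity)]
Let $0\leq t_0<t_1<T$ and $\eps>0$. Consider the set of all $t\in[t_0,t_1]$ with
\begin{equation}
\omega(t)\leq\omega(t_1)+(4\pi+\eps)(t_1-t).
\end{equation}
It is closed and contains $t_1$. If its minimum $t_\ast$ were larger than $t_0$, then by Proposition \ref{prop_der} (one-sided derivative) it would also contain all times slightly less than $t_\ast$. Hence it contains $t_0$. Sending $\eps\to0$, we conclude that
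\begin{equation}
\omega(t_0)+4\pi t_0\leq\omega(t_1)+4\pi t_1.
\end{equation}
Finally, Corollary \ref{cor_leaf} (largest leaf) for a foliation by parallel planes shows that $\omega(t)\leq\pi\operatorname{diam}(M_t)^2$, which tends to zero for $t\to T$. Taking $t_0=0$ and $t_1\to T$ gives \eqref{eq_ext}.
\end{proof}

\subsection{Extinction time estimate}
Next, we bound the extinction time in terms of the volume. Every smooth body $K$ satisfies the Minkowski inequality
\begin{equation}\label{eq_mink}
\left(\int_{\partial K}H\right)^2\geq16\pi\,|\partial K|,
\end{equation}
see \cite{Schneider}, and the quantitative isoperimetric inequality of Fusco-Maggi-Pratelli \cite{FMP},
\begin{equation}\label{eq_fmp}
|\partial K|\geq4\pi R(K)^2\left(1+c_0\,\alpha(K)^2\right),
\end{equation}
where $c_0>0$ is a universal constant.

\begin{proposition}[extinction time]\label{prop_time}
There is a universal constant $c>0$, such that every smooth body satisfies
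\begin{equation}
4T(M)\leq\big(1-c\,\alpha(M)^3\big)R(M)^2.
\end{equation}
\end{proposition}

\begin{proof}
Write $R_t:=R(M_t)$ and $\alpha:=\alpha(M)\in[0,2)$, and set
\begin{equation}
q(t):=\frac{1}{8\pi R_t}\int_{\partial M_t}H.
\end{equation}
By \eqref{eq_mink} and \eqref{eq_fmp} we have
\begin{equation}\label{eq_q}
q(t)^2\geq1+c_0\,\alpha(M_t)^2.
\end{equation}
Since $\frac{d}{dt}|M_t|=-\int_{\partial M_t}H$, we see that $\frac{d}{dt}R_t^2=-4q(t)$. Moreover, $R_t\to0$ for $t\to T$. Using $\sigma=R_t^2$ as a new variable, we thus obtain
\begin{equation}\label{eq_T}
4T=\int_0^{R_0^2}\frac{d\sigma}{q}.
\end{equation}

Suppose $|M_t|\geq(1-\alpha/4)|M|$. Let $B'$ be a ball realizing $\alpha(M_t)$, and let $B\supset B'$ be the concentric ball of radius $R_0$. Since $M_t\subset M$, we can estimate
\begin{equation}
\alpha|M|\leq|M\setminus M_t|+|M_t\triangle B'|+|B\setminus B'|\leq\left(\frac{\alpha}{2}+\alpha(M_t)\right)|M|.
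\end{equation}
Hence $\alpha(M_t)\geq\alpha/2$, and \eqref{eq_q} gives $1/q\leq1-c_1\alpha^2$ for a universal constant $c_1>0$. This applies whenever $(1-\alpha/4)^{2/3}R_0^2\leq\sigma\leq R_0^2$, which is an interval of length at least $\alpha R_0^2/6$. For all other $\sigma$ we have $1/q\leq1$. The assertion now follows from \eqref{eq_T}, with $c=c_1/6$.
\end{proof}

\subsection{Conclusion of the argument}
It remains to combine the above estimates and to remove the smoothness assumption.

\begin{proof}[Proof of Theorem \ref{thm_width} (width and volume)]
For a smooth body, Theorem \ref{thm_mon} (monotonicity) and Proposition \ref{prop_time} (extinction time) yield
\begin{equation}\label{eq_smooth}
\omega(M)\leq4\pi T(M)\leq\big(1-c\,\alpha(M)^3\big)\pi R(M)^2,
\end{equation}
and the foliation is provided by Theorem \ref{thm_opt} (optimal foliation).

Given any convex body $M$, choose smooth bodies $M^j\supset M$ that converge to $M$ in the Hausdorff sense, see \cite[Section 3.4]{Schneider}. Let $\Omega^j_s$ be the regions enclosed by an optimal foliation of $M^j$. By Lemma \ref{lem_regions} (enclosed regions), the sets $\Omega_s^j\cap M$ are admissible in \eqref{def_W}, and
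\begin{equation}
P(\Omega^j_s\cap M;M)\leq P(\Omega^j_s;M^j)\leq\omega(M^j).
\end{equation}
Thus $W(M)\leq\omega(M^j)$. Since $|M^j\setminus M|\to0$, we have $R(M^j)\to R(M)$ and $\alpha(M^j)\to\alpha(M)$. Applying \eqref{eq_smooth} to $M^j$ and passing to the limit proves \eqref{eq_width}.
\end{proof}

For the equality cases, we recall from \cite{BM,BS} that a ball $B\subset\R^3$ of radius $R$ satisfies
\begin{equation}\label{eq_ball}
I_B(v)\geq\pi R^2\left(\frac{2v}{|B|}\right)^{2/3}\qquad\textrm{for } 0<v\leq|B|/2,
\end{equation}
with equality for $v=|B|/2$.

\begin{proof}[Proof of Theorem \ref{thm_main} (bisecting surfaces)]
Every admissible family in \eqref{def_W} contains a set of volume $|M|/2$, so $I_M(|M|/2)\leq W(M)$. If $M$ is not a ball, then $\alpha(M)>0$, and Theorem \ref{thm_width} (width and volume) gives $I_M(|M|/2)<\pi R(M)^2$. For a ball, equality holds by \eqref{eq_ball}.
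\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_const} (isoperimetric constants)]
Let $B$ be a ball of radius $R=R(M)$. Since $a\geq2/3$, it follows from \eqref{eq_ball} that $\gamma_a(B)=\pi R^2(2/|B|)^a$. On the other hand, $\gamma_a(M)\leq I_M(|M|/2)(2/|M|)^a$. By Theorem \ref{thm_main} (bisecting surfaces), this is strictly less than $\gamma_a(B)$ unless $M$ is a ball.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_H} (mean curvature)]
Along the flow we have
\begin{equation}\label{eq_evol}
\partial_tH=\Delta H+|h|^2H\geq\Delta H+\tfrac12H^3.
\end{equation}
The maximum principle gives $H\geq y(t):=(\frac14-t)^{-1/2}$, and thus $T\leq\frac14$. Hence $\omega(M)\leq\pi$ by Theorem \ref{thm_mon} (monotonicity).

If $\omega(M)=\pi$, then $T=\frac14$. The same comparison starting at time $t$ gives $T-t\leq(\min_{\partial M_t}H)^{-2}$, so $\min_{\partial M_t}H=y(t)$ for all $t$. By the strong maximum principle $H\equiv y(t)$, and \eqref{eq_evol} forces $|h|^2=\frac12H^2$. Thus $\partial M$ is umbilic with $H=2$, i.e. it is a unit sphere. Conversely, if $M$ is a unit ball, then $\omega(M)\geq W(M)\geq I_M(|M|/2)=\pi$.
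\end{proof}

\section{Proof of the boundary estimate}\label{sec_bdry}

In this section, $M\subset\R^3$ is any smooth domain, and $\Sigma\subset M$ is a free-boundary minimal disk. Denote by $K$ the Gauss curvature of $\Sigma$, and by $\kappa$ the geodesic curvature of $\partial\Sigma$ in $\Sigma$. If $e$ is a unit tangent vector of $\partial\Sigma$, then $\kappa=\langle D_eN,e\rangle=h(e,e)$, since the conormal is $N$. Moreover, $e$ and $\nu$ form an orthonormal basis of the tangent plane of $\partial M$. Hence,
\begin{equation}\label{eq_split}
H=\kappa+h(\nu,\nu)\qquad\textrm{on }\partial\Sigma.
\end{equation}

Our goal is to find a four-dimensional space of test vector fields. For a tangent vector field $V$ on $\Sigma$, we sum the second variation \eqref{second_var} over its Euclidean coordinates, and write
\begin{equation}
\mathbf{Q}[V]:=\sum_{i=1}^3Q[\langle V,e_i\rangle],
\end{equation}
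where $e_1,e_2,e_3$ is the standard basis of $\R^3$.

\subsection{Harmonic vector fields}
A tangent vector field is called harmonic if its dual 1-form is closed and coclosed. For such fields $\mathbf Q$ is a boundary integral, cf. \cite{Ros,ACS}:

\begin{lemma}[harmonic fields]\label{lem_harm}
Every harmonic vector field $V$ that is smooth up to the boundary satisfies
\begin{equation}\label{eq_harm}
\mathbf Q[V]=\int_{\partial\Sigma}\left(\tfrac12\partial_N|V|^2-h(\nu,\nu)|V|^2\right).
\end{equation}
\end{lemma}

\begin{proof}
Splitting the Euclidean derivative of $V$ into its tangential and normal parts, we see that
\begin{equation}
\sum_{i=1}^3|\nabla\langle V,e_i\rangle|^2=|\nabla V|^2+|A(V,\cdot)|^2.
\end{equation}
Since $\Sigma$ is minimal, we have $|A(V,\cdot)|^2=\frac12|A|^2|V|^2$ and $K=-\frac12|A|^2$. Therefore,
\begin{equation}
\mathbf Q[V]=\int_\Sigma\left(|\nabla V|^2+K|V|^2\right)-\int_{\partial\Sigma}h(\nu,\nu)|V|^2.
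\end{equation}
By the Bochner formula the first integrand equals $\frac12\Delta|V|^2$, and the divergence theorem gives the assertion.
\end{proof}

Now, identify $\Sigma$ conformally with the closed unit disk $D\subset\mathbb C$, with coordinate $z=re^{i\theta}$. The metric takes the form $\rho^2|dz|^2$, where $\rho$ is smooth and positive on $D$. On $\partial D$ the length element is $\rho\,d\theta$, and
\begin{equation}\label{eq_kappa}
\partial_N=\rho^{-1}\partial_r,\qquad\kappa\rho=1+\partial_r\log\rho.
\end{equation}
Let $\mathcal O$ be the space of smooth functions on $D$ that are holomorphic in the interior. Recall that every smooth real function on $\partial D$ is the boundary value of the real part of a function in $\mathcal O$. In particular, we can fix $g\in\mathcal O$ such that $u:=\operatorname{Re}g$ equals $\log\rho$ on $\partial D$.

For $F\in\mathcal O$, let $V_F$ be the vector field dual to the 1-form $\operatorname{Re}(e^gF\,dz)$. It is harmonic, and it depends real-linearly on $F$. We also define a smooth real function on $\partial D$ by
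\begin{equation}
b:=H\rho-1-\partial_ru.
\end{equation}
Since $u$ is harmonic, $\partial_ru$ has average zero, so the average of $b$ is
\begin{equation}\label{eq_beta}
\beta:=\frac{1}{2\pi}\int_0^{2\pi}b\,d\theta=\frac1{2\pi}\int_{\partial\Sigma}H-1.
\end{equation}

\begin{lemma}[reduction to the circle]\label{lem_circle}
For every $F\in\mathcal O$ we have
\begin{equation}\label{eq_circle}
\mathbf Q[V_F]=\int_0^{2\pi}\left(\operatorname{Re}\big({-i}\,\overline F\,\partial_\theta F\big)-b\,|F|^2\right)d\theta.
\end{equation}
\end{lemma}

\begin{proof}
We have $|V_F|^2=e^{2(u-\log\rho)}|F|^2$, which equals $|F|^2$ on $\partial D$. There, the Cauchy-Riemann equations read $\partial_rF=-i\partial_\theta F$. Using also \eqref{eq_kappa}, on $\partial D$ we compute
\begin{equation}
\tfrac12\partial_r|V_F|^2=\operatorname{Re}\big({-i}\,\overline F\,\partial_\theta F\big)+(\partial_ru+1-\kappa\rho)|F|^2.
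\end{equation}
Plugging this into Lemma \ref{lem_harm} (harmonic fields) gives
\begin{equation}
\mathbf Q[V_F]=\int_0^{2\pi}\left(\operatorname{Re}\big({-i}\,\overline F\,\partial_\theta F\big)-\big((\kappa+h(\nu,\nu))\rho-1-\partial_ru\big)|F|^2\right)d\theta.
\end{equation}
By \eqref{eq_split}, the coefficient of $-|F|^2$ is $b$.
\end{proof}

\subsection{Choice of gauge}
We have no pointwise control of $b$. The following proposition shows that only its average matters.

\begin{proposition}[test fields]\label{prop_test}
There is a complex two-dimensional subspace $\mathcal F\subset\mathcal O$, such that all $F\in\mathcal F$ satisfy
\begin{equation}\label{eq_test}
\mathbf Q[V_F]\leq(1-\beta)\int_0^{2\pi}|F|^2\,d\theta.
\end{equation}
\end{proposition}

\begin{proof}
Since $b-\beta$ has average zero, it is the derivative of a smooth real periodic function $\vartheta$. Choose $w\in\mathcal O$ with $2\operatorname{Im}w=\vartheta$ on $\partial D$, and set
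\begin{equation}
\mathcal F:=\left\{e^w(a_0+a_1z)\,:\,a_0,a_1\in\mathbb C\right\}.
\end{equation}
Given $F=e^w(a_0+a_1z)$, consider the function $G:=e^{-i\vartheta}F$ on $\partial D$. Then $|G|=|F|$, and
\begin{equation}
-i\,\overline F\,\partial_\theta F=-i\,\overline G\,\partial_\theta G+(b-\beta)|G|^2.
\end{equation}
Expanding $G=\sum_{k\in\mathbb Z}G_ke^{ik\theta}$, we can thus rewrite \eqref{eq_circle} as
\begin{equation}\label{eq_fourier}
\mathbf Q[V_F]=2\pi\sum_{k\in\mathbb Z}(k-\beta)|G_k|^2.
\end{equation}
On the other hand, $i\vartheta=w-\overline w$ on $\partial D$, so
\begin{equation}
G=e^{\overline w}\left(a_0+a_1e^{i\theta}\right).
\end{equation}
The function $e^{\overline w}$ is antiholomorphic, and hence its boundary values contain only nonpositive frequencies. It follows that $G_k=0$ for $k\geq2$. Together with \eqref{eq_fourier} and Parseval's identity, this implies \eqref{eq_test}.
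\end{proof}

\subsection{Balancing}
We can now finish the proof.

\begin{proof}[Proof of Theorem \ref{thm_bdry} (boundary estimate)]
Let $\phi_1$ be a first eigenfunction of the form $Q$ with respect to the inner product of $L^2(\Sigma)$. Since the index of $\Sigma$ is at most one, $Q[\phi]\geq0$ for every $\phi$ that is $L^2$-orthogonal to $\phi_1$.

Let $\mathcal F$ be the space from Proposition \ref{prop_test} (test fields), and consider the real-linear map
\begin{equation}
\mathcal F\to\R^3,\qquad F\mapsto\int_\Sigma\phi_1V_F.
\end{equation}
Since $\mathcal F$ has real dimension four, the kernel contains some $F\neq0$. All three coordinates of $V_F$ are then orthogonal to $\phi_1$, so $\mathbf Q[V_F]\geq0$. A nonzero holomorphic function cannot vanish identically on $\partial D$, so \eqref{eq_test} forces $\beta\leq1$. By \eqref{eq_beta}, this means that $\int_{\partial\Sigma}H\leq4\pi$.
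\end{proof}

\begin{remark}[sharpness]
An equatorial disk in the unit ball has index one and satisfies $\int_{\partial\Sigma}H=4\pi$, so the constant is optimal. For disks of index at most $k$, the same proof with polynomials of degree at most $\lfloor3k/2\rfloor$ gives $\int_{\partial\Sigma}H\leq2\pi(1+\lfloor3k/2\rfloor)$.
\end{remark}

\end{document}
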